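\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Teich}{\mathcal{T}}
\newcommand{\Rep}{\mathcal{R}}
\newcommand{\Rne}{\mathcal{R}^{\mathrm{ne}}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\SLC}{\mathrm{SL}_2(\mathbb{C})}
\newcommand{\slo}{\mathfrak{sl}_2}
\newcommand{\Mod}{\mathrm{Mod}(\Sigma)}
\newcommand{\QD}{\operatorname{QD}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\diag}{\operatorname{diag}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

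\begin{document}
\title[Constraining the curve and the monodromy]{Holomorphic $\slo$-systems with constraints on the curve and the monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a $C^1$ submanifold of the space of pairs $(X,\rho)$, where $X$ is a Riemann surface of genus $g\ge2$ and $\rho$ is a non-elementary representation of the surface group into $\SLC$. We show that if its real dimension is at least $6g-6$, then for a dense set of its points $\rho$ is, up to a change of marking, the monodromy of a holomorphic connection on $X\times\C^2$. The bound $6g-6$ is optimal. Keeping $\rho$ fixed, we recover the theorem of Lin and Markovi\'c. Keeping $X$ fixed, we find that the Fuchsian monodromies over any given Riemann surface are dense in the moduli space. We also find a dense set of Riemann surfaces that carry such a connection whose monodromy group is their own uniformising group. The proof combines the WKB analysis at Jenkins-Strebel differentials, Zariski closures of mapping class group orbits, and Weyl's equidistribution theorem.
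\end{abstract}

\maketitle

\section{Introduction}
Fix a closed oriented surface $\Sigma$ of genus $g\ge 2$, with Teichm\"uller space $\Teich$, mapping class group $\Mod$, and moduli space $\mathcal M(\Sigma)$. We write $\Rep$ for the $\SLC$-character variety of $\pi_1(\Sigma)$, and
$$
\Rne\subset\Rep^s\subset\Rep
$$
for the sets of non-elementary and of irreducible representations. Here non-elementary means that the image has no finite orbit in $\mathbb H^3\cup\partial\mathbb H^3$.

An \emph{$\slo$-system} on $X\in\Teich$ is a connection $d+A$ on $X\times\C^2$, where $A$ is a traceless matrix of holomorphic $1$-forms. Its monodromy is denoted by $\rho_{(X,A)}$. We say that a pair $(X,\rho)$ is \emph{realisable} if it belongs to
$$
\PP=\{(X,\rho)\in\Teich\times\Rep^s:\ \rho\circ\varphi=\rho_{(X,A)}\text{ for some $A$ and some }\varphi\in\Mod\}.
$$
The set $\PP$ is invariant under the action of $\Mod$ on each factor separately.

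\subsection{Realisable pairs}
Lin and Markovi\'c \cite[Theorem 1.1]{l-m} proved that if $\rho$ is discrete and faithful, then $(X,\rho)$ is realisable for a dense set of $X\in\Teich$. They deduced that every compact quotient of $\SLC$ contains a curve of genus at least two, which had been asked by Ghys and by Huckleberry-Winkelmann.

Their theorem says that $\PP$ is dense in certain submanifolds of the form $\Teich\times\{\rho\}$. These have real dimension $6g-6$. We show that, among non-elementary representations, the dimension is all that matters.

\begin{theorem}\label{thm-main}
Let $Y\subset\Teich\times\Rne$ be a $C^1$ submanifold of real dimension at least $6g-6$. Then the realisable pairs are dense in $Y$.
\end{theorem}

The submanifold $Y$ need not be closed or complex, and there is no genericity assumption. For instance, it may lie over the hyperelliptic locus, or consist of real representations. Taking $Y=\Teich\times\{\rho\}$ gives the theorem of \cite{l-m}, for any non-elementary $\rho$.

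\begin{remark}
The map $(X,A)\mapsto\rho_{(X,A)}$ was studied in genus two by Calsamiglia-Deroin-Heu-Loray \cite{c-d-h-l}, who showed that it is a local biholomorphism on the irreducible locus. For complex projective structures, the possible monodromies were determined by Gallo-Kapovich-Marden \cite{g-k-m}. The density in $\mathcal M(\Sigma)$ of the projective structures with a given monodromy is due to Gupta \cite{gupta} and Baba-Gupta \cite{b-g}. In these existence theorems, as in \cite{l-m}, the Riemann surface must be left free to move in every direction.
\end{remark}

\subsection{Prescribing the Riemann surface}
Theorem \ref{thm-main} allows us to fix the Riemann surface, or to tie it to the monodromy.

\begin{theorem}\label{thm-main-1} The following hold.
\begin{itemize}
\item[(a)] Let $X\in\Teich$ be arbitrary. The monodromies of the $\slo$-systems on $X$, taken with all markings, are dense in every $C^1$ submanifold $V\subset\Rne$ of real dimension at least $6g-6$.
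\item[(b)] Let $X\in\Teich$ be arbitrary. As $\Gamma$ ranges over the images of the Fuchsian monodromies of $\slo$-systems on $X$, the surfaces $\mathbb H^2/\Gamma$ form a dense subset of $\mathcal M(\Sigma)$.
\item[(c)] For a dense set of $X\in\mathcal M(\Sigma)$ there is an $\slo$-system on $X$ whose monodromy is an isomorphism onto a Fuchsian group $\Gamma$ with $\mathbb H^2/\Gamma\cong X$.
\end{itemize}
\end{theorem}
\begin{proof}
For (a) take $Y=\{X\}\times V$. Let $u:\Teich\to\Rne$ be a continuous choice of lifts to $\mathrm{SL}_2(\R)$ of the uniformising representations. It is a real analytic embedding. For (b) take $V=u(\Teich)$, and for (c) take $Y$ to be the graph of $u$.
\end{proof}

\begin{remark}
The first Fuchsian monodromies were found by Biswas-Dumitrescu-Heller-Heller \cite{b-d-h-h}, on a particular hyperelliptic curve of each genus. In (b) and (c) a fundamental solution of the system descends to a holomorphic map $X\to\SLC/\Gamma$ which is an isomorphism on fundamental groups. So in (c) the curve $\mathbb H^2/\Gamma$ maps holomorphically to $\SLC/\Gamma$.
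\end{remark}

\subsection{Sharpness}
Neither of the two hypotheses in Theorem \ref{thm-main}, on the dimension and on the representations, can be relaxed.

\begin{proposition}
The set $\PP$ is contained in $\Teich\times\Rne$. If $Y$ is a $C^1$ submanifold of real dimension less than $6g-6$, relatively compact in a chart of $\Teich\times\Rep^s$, then almost every small translate of $Y$ is disjoint from $\PP$.
\end{proposition}
\begin{proof}
An irreducible elementary representation is unitary or preserves a pair of lines. Holomorphic sections of a flat unitary bundle are parallel, so a system with unitary monodromy has $A=0$. In the second case the trivial bundle splits, on a double cover, into two invariant line bundles. The projection onto either one is a holomorphic matrix, hence constant. Thus $A$ preserves a constant line, and the monodromy is reducible.

Up to conjugation, the systems with irreducible monodromy form a manifold of complex dimension $(3g-3)+(3g-3)$. So $\PP$ is a countable union of smooth images of a manifold of real dimension $12g-12$, inside a manifold of real dimension $18g-18$. In the chart, the set of differences $\PP-Y$ therefore has measure zero.
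\end{proof}

\subsection{The strategy}
From \cite{l-m} we take the idea of applying a large mapping class to $\rho$ and then looking for a large system. Our mapping classes are twists along a pants decomposition, and we do not use the non-abelian Hodge correspondence.
\vskip .1cm
\noindent\textbf{Step 1: Solving the monodromy equations.} Suppose that $-\det A$ is close to a large Jenkins-Strebel differential with $3g-3$ cylinders. Then the length and twist coordinates $(\ell,\tau)$ of $\rho_{(X,A)}$ are approximated by the periods of that differential. This principle is due to Hollands-Neitzke \cite[\S10.1]{h-n}, following Gaiotto-Moore-Neitzke \cite{g-m-n}, and we prove the version that we need. The coordinates only matter modulo $2\pi i$ and modulo the Dehn twists $\tau\mapsto\tau+N\ell$. With this freedom, Brouwer's theorem produces realisable pairs in $Y$ as soon as one linear map is invertible.
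\vskip .1cm
\noindent\textbf{Step 2: General position.} To make this map invertible we choose the pants decompositions for $X$ and for $\rho$ independently. For $\rho$, we show that the Zariski closure of a mapping class group orbit of tangent vectors is invariant under a full symplectic group. Passing from Dehn twists to twist flows is a familiar device, see \cite{g-x}, \cite{c-l}. Here it is applied to the derivatives of the twists.
\vskip .1cm
\noindent\textbf{Step 3: Real representations.} Step 2 must fail when $Y$ consists of real representations and is close to vertical, as in Theorem \ref{thm-main-1}(b), because the lengths then vary in only $3g-3$ real directions. In this case we use one more term of the WKB expansion. Along suitable progressions of systems with real monodromy the ratio $\tau/\ell$ is nearly a polynomial, and Weyl's theorem applies.

\subsection{Organisation of the paper}
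In Section \ref{s-reduction} we state two existence theorems and a general position result, and derive Theorem \ref{thm-main} from them. General position is established in Sections \ref{s-mcg} and \ref{s-pants}. In Section \ref{s-det} we construct families of large systems, and in Section \ref{s-wkb} we compute their monodromy. The two existence theorems are proved in Sections \ref{s-A} and \ref{s-B}.

\section{Reduction to two existence theorems}\label{s-reduction}
Throughout the paper $n=3g-3$. Products and quotients of vectors in $\C^n$ are taken componentwise, and pants decompositions are ordered.

\subsection{Twists}
Let $\gamma$ be a simple closed curve with $\rho(\gamma)$ loxodromic. Write its eigenvalues as $e^{\pm\ell_\gamma}$, with $\re\ell_\gamma>0$. Cutting the flat bundle along $\gamma$ and regluing by $\diag(z,z^{-1})$ in an eigenbasis gives a representation $\Phi_z(\rho)$. Its traces are Laurent polynomials in $z$. The value $z=e^{N\ell_\gamma}$ gives the $N$-th power of a Dehn twist along $\gamma$. Let $t_\gamma\in T_\rho\Rep$ be the derivative at $z=1$. By \cite{goldman}, the Goldman symplectic form $\xi$ can be normalised so that
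$$
d\ell_\gamma=\xi(t_\gamma,\cdot).
$$

\begin{definition}
A representation $\rho$ is \emph{admissible} for a pants decomposition $(\gamma_1,\dots,\gamma_n)$ if each $\rho(\gamma_i)$ is loxodromic and, for each essential simple arc in one of the pants, the two boundary loops at its ends (joined by the arc) have images with no common eigenvector.
\end{definition}

There are finitely many such arcs up to isotopy. Hence $\rho$ is admissible whenever it is loxodromic on a certain finite set of non-trivial elements, namely the $\gamma_i$ and the commutators of these pairs of loops. An admissible $\rho$ is irreducible on each pair of pants. We write $\ell_i=\ell_{\gamma_i}$ and $t_i=t_{\gamma_i}$. The $t_i$ are $\xi$-orthogonal, and they are linearly independent by the Mayer-Vietoris sequence.

We call $\rho\in\Rne$ \emph{real} if it preserves a circle in $\partial\mathbb H^3$. The real representations form a closed submanifold $\Rep_\R\subset\Rne$ of real dimension $2n$. Its tangent space $H^1(\pi_1(\Sigma),\slo(\R))$ is a real form of $T_\rho\Rep$, on which $\xi$ is real, and it contains the vectors $t_\gamma$.

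\subsection{Period coordinates}
Let $\QD(X)$ be the space of holomorphic quadratic differentials on $X$, and suppose $q\in\QD(X)$ has simple zeros. Let $H=H_q$ be the anti-invariant part of the first real cohomology of the double cover defined by $\sqrt q$. It has dimension $2n$, and carries the intersection form $\omega$. The class
$$
Z(q)=[\sqrt q]\in H_\C
$$
is a local holomorphic coordinate on the bundle of quadratic differentials over $\Teich$, see \cite{veech}. Let $\pi_q:H_\C\to T_X\Teich$ be the derivative of the bundle projection. Its kernel is
$$
H^{1,0}=\{\partial_\phi Z=[\phi/2\sqrt q]:\ \phi\in\QD(X)\}.
$$
It follows that each of $\re Z$ and $\im Z$ is a local real coordinate on $\QD(X)$, and that $\pi_q:H\to T_X\Teich$ is an isomorphism over $\R$. We use it to transfer $\omega$ to $T_X\Teich$, where it becomes, up to sign, the imaginary part of a Hermitian inner product.

Stretching $q$ horizontally, and applying the Riemann bilinear relations, give the standard formulas
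\begin{equation}\label{eq-mu}
\mu_q:=\pi_q(\re Z(q))=\tfrac12\big[\,\bar q/|q|\,\big],\qquad \omega(\mu_q,u)=\re\Big(c\int_X uq\Big),
\end{equation}
where $c\ne0$ is a constant. By Teichm\"uller's theorem, $\mu_q$ takes every direction in $T_X\Teich$ as $q$ ranges over $\QD(X)\setminus\{0\}$.

The vertical foliation of $q$ is given by $|\re\sqrt q|$. By Hubbard-Masur \cite{h-m}, it defines a homeomorphism from $\QD(X)$ to the space of measured laminations. A weighted multicurve $\sum h_i\gamma_i$ corresponds to a differential made of vertical cylinders with cores $\gamma_i$ and widths $h_i$. If its zeros are simple, then
$$
\re Z(q)=\sum h_ie_i,
$$
where $e_i\in H$ is represented by $\re\sqrt q/h_i$ over the $i$-th cylinder and by zero elsewhere. The class $e_i$ is Poincar\'e dual to the lifted core. These classes are independent and $\omega$-orthogonal. The period along $\gamma_i$ is a linear functional $a_i$ on $H_\C$, and it is a non-zero real multiple of $\omega(e_i,\cdot)$. We fix its sign by $a_i(Z(q))\in i\R_{>0}$.

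\begin{definition}
A \emph{pants differential} is a differential with simple zeros which is made of $n$ vertical cylinders. It is \emph{Diophantine} if for some $C>0$ we have $|w(\im Z(q))|\ge C^{-1}|w|^{-C}$ for all non-zero integral linear functionals $w$ on $H$.
\end{definition}

\subsection{The existence theorems}
In Lemma \ref{lemma-family} we attach to each $X\in\Teich$ a non-empty Zariski open set $\B(X)\subset\QD(X)$ of differentials with simple zeros.

We say that a $C^1$ submanifold $Y\subset\Teich\times\Rne$ is \emph{uniform} if
\begin{itemize}
\item it is connected and of real dimension $2n$,
\item its projection to $\Teich$ has constant rank,
\item either all or none of its surfaces are hyperelliptic,
\item either all or none of its representations are real.
\end{itemize}
Given $(X,\rho)\in Y$, let $W$ be the tangent space to $Y$ at this point, let $U\subset T_X\Teich$ be its projection, and set $W_0=W\cap T_\rho\Rep$.

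Suppose that $q\in\B(X)$ is a pants differential and that $\rho$ is admissible for its cores. Set
$$
\nu_i=\frac{h_i}{\re\ell_i(\rho)},\qquad \beta_i=\pi_q(e_i),\qquad L_i=a_i\circ(\pi_q|_H)^{-1}:T_X\Teich\to\R.
$$
In the next two theorems $Y$ is uniform, and $X,\rho,q$ are as just described.

\begin{theorem}\label{thm-A}
Suppose that the real linear map
$$
M:W\to T_X\Teich,\qquad M(u,v)=u-\sum_i\nu_i\,d\ell_i(v)\,\beta_i,
$$
is invertible. Then $Y\cap\PP\ne\emptyset$.
\end{theorem}

\begin{theorem}\label{thm-B}
Suppose that $Y\subset\Teich\times\Rep_\R$, that $q$ is Diophantine, and that
$$
M':U\to T_\rho\Rep_\R/W_0,\qquad M'(u)=\sum_i\pm\,\nu_iL_i(u)\,t_i,
$$
is invertible for every choice of signs. Then $Y\cap\PP\ne\emptyset$.
\end{theorem}

If $U=0$, then $M'$ is a map between zero spaces and the last condition is empty.

\begin{proposition}\label{prop-position}
Let $Y$ be uniform and $(X,\rho)\in Y$. After applying an element of $\Mod\times\Mod$ to $Y$ and $(X,\rho)$, there is a $q$ satisfying the hypotheses of Theorem \ref{thm-A} or those of Theorem \ref{thm-B}.
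\end{proposition}

\subsection{Proof of Theorem \ref{thm-main}}
The hyperelliptic locus and $\Rep_\R$ are closed, and the rank of a $C^1$ map is locally constant where it is maximal. So every non-empty open subset of $Y$ contains a uniform submanifold. This submanifold meets $\PP$ by the three results above, since $\PP$ is invariant under $\Mod\times\Mod$. \qed

\section{Mapping class group orbits}\label{s-mcg}
In this section $\rho$ is non-elementary. If $\rho$ is real we let $\K=\R$ and $T^\K_\rho=T_\rho\Rep_\R$. Otherwise we let $\K=\C$ and $T^\K_\rho=T_\rho\Rep$. Set $\kappa=\dim_\R\K$. Our aim is the following.

\begin{proposition}\label{prop-mcg}
Let $V\subset T^\K_\rho$ be a real subspace with $\dim_\R V\le\kappa n$, and let $\mathfrak L$ be a finite set of pants decompositions. After applying a mapping class to $(\rho,V)$, the following holds for each member of $\mathfrak L$: the representation $\rho$ is admissible, and for every $j\le n$ the map $(d\ell_1,\dots,d\ell_j):V\to\K^j$ has maximal real rank.
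\end{proposition}

\subsection{Making curves loxodromic}
The first lemma is a version of Baumslag's argument with large powers \cite{baumslag}.

\begin{lemma}\label{lemma-lox}
\textup{(a)} For each finite $F\subset\pi_1(\Sigma)\setminus\{1\}$, some representation in the orbit of $\rho$ is loxodromic on $F$.

\textup{(b)} There are finitely many simple curves, loxodromic for $\rho$, whose vectors $t_\gamma$ span $T_\rho\Rep$, and which form a connected graph if $\gamma$ and $\delta$ are joined whenever $\xi(t_\gamma,t_\delta)\ne0$.
\end{lemma}
\begin{proof}
By \cite[Part A, see \S1.7]{g-k-m}, there is a pants decomposition $c_1,\dots,c_n$ such that $\rho$ maps the group of each pair of pants isomorphically onto a Schottky group of rank two. Reglue along each $c_i$ with a parameter $z_i$.

Let $w$ be a non-trivial closed curve in minimal position, crossing $c_i$ exactly $m_i$ times. If all $m_i$ vanish, then $w$ is loxodromic for all $z$. Otherwise its holonomy is an alternating product of matrices $\diag(z_i,z_i^{-1})^{\pm1}$ and of transports along essential arcs in the pants, written in the eigenbases at their ends. These transports have no zero entry, because non-commuting elements of a Schottky group have no common fixed point. So the trace of $w$ has degree $m_i$ in $z_i$, and the coefficient of $\prod z_i^{m_i}$ is not zero.

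Let $D$ be the product of the Dehn twists along the $c_i$, and put $z_i=e^{N\ell_{c_i}}$. We find that $\rho(D^Nw)$ is loxodromic for large $N$, and that the derivative of $\log\tr\rho(D^Nw)$ along $t_{c_i}$ tends to $m_i$. This proves (a).

For (b), choose simple curves $\delta_i$ which cross $c_i$ and no other $c_j$, and a simple curve $\delta_0$ which crosses all the $c_i$. Take the curves $c_i$ and $D^N\delta_i$, with $N$ large. The matrix $\xi(t_{c_i},t_{D^N\delta_j})$, $1\le i,j\le n$, is diagonal and invertible, and $\xi(t_{c_i},t_{c_j})=0$. So the vectors span. The curve $D^N\delta_0$ makes the graph connected.
\end{proof}

Let $\mathcal G_\rho$ be the group generated by the transvections
$$
v\mapsto v+s\,\xi(t_\gamma,v)\,t_\gamma,\qquad s\in\R,
$$
of $T_\rho\Rep$, where $\gamma$ runs over the simple curves that are loxodromic for $\rho$. Embed $\Rep$ in an affine space by trace functions. We give $(T\Rep^s)^{\oplus k}$, $k\ge0$, the real Zariski topology, whose closed sets are defined by polynomials in the coordinates and their conjugates.

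\begin{lemma}\label{lemma-closure}
Let $\mathbf v\in(T_\rho\Rep)^k$, let $\mathcal O$ be its $\Mod$-orbit, and let $\mathcal Z$ be the real Zariski closure of $\mathcal O$.
\begin{itemize}
\item[(a)] For each finite $F\subset\pi_1(\Sigma)\setminus\{1\}$, the set $\mathcal O_F$ of points of $\mathcal O$ whose representation is loxodromic on $F$ is Zariski dense in $\mathcal Z$.
\item[(b)] $\mathcal G_\rho\mathbf v\subset\mathcal Z$.
\item[(c)] The orbit of $\rho$ is dense in $\Rep$ for the complex Zariski topology.
\end{itemize}
\end{lemma}
\begin{proof}
(a) The closures of the sets $\mathcal O_F$ decrease as $F$ grows. The topology is Noetherian, so their intersection equals one of them. By Lemma \ref{lemma-lox} it contains a point of $\mathcal O$. It is also invariant, since $\Mod$ permutes the sets $\mathcal O_F$. Hence it equals $\mathcal Z$.

(b) Let $\mathbf v'\in\mathcal Z$ lie over $\rho$, let $\gamma$ be simple and loxodromic, and set $\lambda=e^{\ell_\gamma(\rho)}$. The derivative at $\rho$ of the $N$-th power of the Dehn twist is the value at $(z,s)=(\lambda^N,N)$ of
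$$
d\Phi_z\circ\big(1+s\,t_\gamma\otimes d\ell_\gamma\big).
$$
Apply this map to $\mathbf v'$, and evaluate a polynomial that vanishes on $\mathcal Z$. The result has the form $\sum_js^jc_j(z)$, where the $c_j$ are Laurent polynomials in $z$ and $\bar z$. It vanishes at every $(\lambda^N,N)$. The sequences $N^j\mu^N$ are linearly independent for distinct pairs $(j,\mu)$, so $c_j(\lambda^N)=0$ for all $j$ and $N$. In particular $c_j(1)=0$. Thus the transvections preserve the fibre of $\mathcal Z$ over $\rho$.

(c) Consider the complex Zariski closure of the orbit in $\Rep^s$. Its singular locus is a proper closed invariant subset, so it does not contain $\rho$. The closure contains $\Phi_z(\rho)$ for $z=\lambda^N$, and hence for all $z$ near $1$. By Lemma \ref{lemma-lox}(b), its tangent space at $\rho$ is $T_\rho\Rep$. Since $\Rep$ is irreducible \cite{r-b-c}, the claim follows.
\end{proof}

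\subsection{The group generated by the transvections}

\begin{lemma}\label{lemma-sp}
$\mathcal G_\rho$ is the symplectic group of the $\K$-vector space $T^\K_\rho$.
\end{lemma}
\begin{proof}
Identify the symplectic Lie algebra with the symmetric square. Then $\mathcal G_\rho$ is the connected Lie group whose Lie algebra $\mathfrak g$ is generated over $\R$ by the squares $t_\gamma^2$.

Suppose that a Lie algebra over $\K$ contains $\mathrm{Sym}^2E$ and $t^2$, where $\xi(t,E)\ne0$. The bracket $[t^2,u^2]$ is a non-zero multiple of $tu$ whenever $\xi(t,u)\neq0$, and such vectors $u$ span $E$. So the algebra contains $\mathrm{Sym}^2(E+\K t)$. By induction along the graph of Lemma \ref{lemma-lox}(b), the squares $t_\gamma^2$ generate the whole symplectic algebra over $\K$. This proves the lemma if $\rho$ is real.

If $\rho$ is not real, we have shown that $\mathfrak g+i\mathfrak g=\mathfrak{sp}(T_\rho\Rep)$. As $\mathfrak g\cap i\mathfrak g$ is an ideal, $\mathfrak g$ is either the whole algebra or a real form of it. On a real form the Killing form is real, which gives
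\begin{equation}\label{eq-real}
\xi(t_\alpha,t_\beta)^2\in\R\quad\text{for all loxodromic simple curves }\alpha,\beta.
\end{equation}
The next claim rules this out.
\end{proof}

\begin{claim}
If \eqref{eq-real} holds, then $\rho$ is real.
\end{claim}
\begin{proof}
Condition \eqref{eq-real} holds on the whole orbit of $\rho$. Let $\alpha,\beta$ be simple loops crossing once. Take a point of the orbit at which their images $A,B$, and also $[A,B]$, are loxodromic. Write $A=\diag(\lambda,\lambda^{-1})$ and $B=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$, so that $bc\ne0$ and $(a,d)\ne(0,0)$. As $N$ tends to one of $\pm\infty$, the trace $x_N=a\lambda^N+d\lambda^{-N}$ of the simple curve $\beta\alpha^N$ tends to infinity. We compute
$$
\xi(t_\alpha,t_{\beta\alpha^N})^2=\frac{(a\lambda^N-d\lambda^{-N})^2}{x_N^2-4}=1-\frac{4bc}{x_N^2-4}.
$$
So $(x_{N+1}^2-4)/(x_N^2-4)$ is real, and in the limit $\lambda^2$ is real. By Lemma \ref{lemma-closure}(a), we conclude that $\tr^2$ is real on every non-separating simple curve, at every point of the orbit.

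View $\Sigma$ as a $4g$-gon with opposite sides identified. The segments joining the midpoints of opposite sides give generators $g_1,\dots,g_{2g}$ of $\pi_1(\Sigma)$, any two of which cross once. The curves $g_j$ and $g_jg_k^{\pm1}$ ($j\ne k$) are simple and non-separating. For $j\ge3$, so are the two boundary curves of a neighbourhood of $g_1\cup g_2\cup g_j$. These are represented by a word $g_1^{\pm1}g_2^{\pm1}g_j^{\pm1}$ and by the same word read backwards. By Lemma \ref{lemma-closure}(c) we may assume that, for each $j$, the traces of these two words have non-zero sum. We may also assume that all $\tr\rho(g_j)\neq0$, and that $\tr\rho([g_1,g_2])\ne2$.

Write $2\rho(g_j)^{\pm1}/\tr\rho(g_j)=1\pm u_j$, where $u_j$ is traceless, and put $\langle u,u'\rangle=\frac12\tr(uu')$. Then $\langle u_j,u_j\rangle=1-4/\tr^2\rho(g_j)$ is real. Both numbers $(1\pm\langle u_j,u_k\rangle)^2$ are real, so $\langle u_j,u_k\rangle$ is real. The normalised half-traces of the two words of length three are $r\pm\frac12\tr(u_1u_2u_j)$, where $r$ is real and non-zero. Both have real squares, so $\tr(u_1u_2u_j)$ is real.

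The real span of $1,u_1,u_2,u_1u_2$ is a real form of the algebra of $2\times2$ matrices. Each $u_j$ has real trace pairing with this basis, and therefore lies in its real span. Hence the projective image of $\rho$ is conjugate into $\mathrm{PGL}_2(\R)$ or $\mathrm{PU}(2)$. The second case is excluded since $\rho$ is non-elementary.
\end{proof}

\subsection{Proof of Proposition \ref{prop-mcg}}
We need some linear algebra, which will be used again in the next section.

\begin{lemma}\label{lemma-linear}
Let $(E,\xi)$ be a symplectic space of dimension $2m$ over $\K$, and let $V\subset E$ be a real subspace with $\dim_\R V\le\kappa m$. There are independent, pairwise orthogonal vectors $f_1,\dots,f_m$ such that $(\xi(f_i,\cdot))_{i\le j}:V\to\K^j$ has maximal real rank for every $j$. For $f_1$ one can take any non-zero vector such that $\K f_1\cap V=0$ and $\xi(f_1,\cdot)|_V$ has maximal real rank.
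\end{lemma}
\begin{proof}
Each of the two conditions on $f_1$ defines a non-empty real Zariski open set. For $\K=\R$ this is clear. For $\K=\C$ it holds because two complex functionals that are independent over $\R$ take values independent over $\R$ at some vector. Given such an $f_1$, the space $V\cap f_1^\perp$ has dimension at most $\kappa(m-1)$, and it injects into $f_1^\perp/\K f_1$. We conclude by induction.
\end{proof}

By Lemma \ref{lemma-lox} we may assume that $\rho$ is admissible for all members of $\mathfrak L$. The symplectic group acts transitively on the $n$-tuples of independent, pairwise orthogonal vectors. So by Lemmas \ref{lemma-sp} and \ref{lemma-linear}, for each member of $\mathfrak L$ the rank conditions are satisfied by some $\mathcal G_\rho$-translate of $V$. Since $\mathcal G_\rho$ is connected, a generic translate satisfies them for all members at once.

Let $\mathbf v$ be a basis of $V$. When written with $d\tr_{\gamma_i}$ in place of $d\ell_i$, the required lower bounds on the ranks are real Zariski open conditions on $\mathbf v$. By Lemma \ref{lemma-closure}(b) they hold at a point of $\mathcal Z$. By Lemma \ref{lemma-closure}(a) they hold at a point of $\mathcal O_F$, where we choose $F$ to guarantee admissibility. \qed

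\section{Constructing a pants differential}\label{s-pants}
Here we prove Proposition \ref{prop-position}. Fix $X\in\Teich$. Let $\mathcal N$ be the set of pairs $(q,E_\bullet)$, where $q\in\B(X)$ and
$$
\R\cdot\re Z(q)=E_1\subset E_2\subset\dots\subset E_n\subset H_q
$$
is a flag of isotropic subspaces with $\dim E_j=j$. This is a connected real analytic manifold. We call a property \emph{generic} if it holds outside a proper closed real analytic subset of $\mathcal N$. Finitely many generic properties hold simultaneously on an open dense set.

\subsection{Flags of cylinders}

\begin{lemma}\label{lemma-flags}
For a dense set of $(q,E_\bullet)\in\mathcal N$ there is a pants decomposition $(\gamma_i)$, and there are classes $e_i\in H_q$ with $E_j=\langle e_1,\dots,e_j\rangle$ and $\re Z(q)=h_1^0e_1$, $h_1^0>0$, such that the following holds. For all $h\in\R^n_{>0}$ near $(h^0_1,0,\dots,0)$, the differential $q_h\in\B(X)$ near $q$ defined by $\re Z(q_h)=\sum h_ie_i$ is a pants differential with cores $\gamma_i$, widths $h_i$, and classes $e_i$.
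\end{lemma}
\begin{proof}
Recall that on a connected surface the weighted curves of a given topological type are dense in the space of measured laminations. Indeed, weighted simple curves are dense \cite{f-l-p}, and high twists along a curve $\delta$ make any curve crossing $\delta$ converge projectively to $\delta$.

Start with any $(q^0,E^0_\bullet)\in\mathcal N$. We work in a small neighbourhood of $q^0$ in $\B(X)$, which $\re Z$ identifies with a convex set $O\subset H$. In it we construct differentials $q^j$, made of $j$ cylinders with cores $\gamma_1,\dots,\gamma_j$ and classes $e_1,\dots,e_j$, such that $E_j=\langle e_1,\dots,e_j\rangle$ is as close to $E_j^0$ as we wish. For $j<n$, exactly one component $\Sigma_j$ of the complement of the cores will not be a pair of pants. To obtain $q^1$, approximate the vertical lamination of $q^0$ by a weighted non-separating curve.

Given $q^j$, choose $v\in E_j^\perp\setminus E_j$ such that $E_j+\R v$ is close to $E^0_{j+1}$. Add a small multiple of $v$ to $\re Z(q^j)$. The periods of $\gamma_1,\dots,\gamma_j$ remain imaginary, so these curves are still cores of vertical cylinders. The new lamination is therefore $\sum_{i\le j}h_i\gamma_i+\lambda$, where $h_i>0$ and $\lambda$ is supported in the interior of $\Sigma_j$. We have $\lambda\ne0$ because $v\notin E_j$. Approximate $\lambda$ by a weighted curve $\gamma_{j+1}$, which is non-separating if $\Sigma_j$ has positive genus and cuts off a pair of pants otherwise. This defines $q^{j+1}$. The class of a cylinder is unchanged by small perturbations. So $E_{j+1}$ contains $E_j$ and the vector $\re Z(q^{j+1})-\re Z(q^j)$, whose direction is arbitrarily close to that of $v$.

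We take $q=q^1$. Consider the convex set of $h\in\R^n_{>0}$ with $\sum h_ie_i\in O$. The subset on which $q_h$ has cores $\gamma_i$, widths $h_i$ and classes $e_i$ is open and closed. This follows from the Hubbard-Masur theorem and the fact that the classes are locally constant. The subset contains the widths of $q^n$, so it is everything.
\end{proof}

\subsection{The Diophantine condition}

\begin{lemma}\label{lemma-dioph}
For generic $(q,E_\bullet)$, almost every $q'\in\B(X)$ near $q$ with $\re Z(q')\in E_n$ satisfies the Diophantine condition. Here we use the Lebesgue measure on $E_n$.
\end{lemma}
\begin{proof}
We use the cubic form of Donagi-Markman \cite{d-m} on $\QD(X)$,
$$
C(\phi_1,\phi_2,\phi_3)=\omega(\partial_{\phi_1}\partial_{\phi_2}Z,\partial_{\phi_3}Z)=c\sum_{q(x)=0}\phi_1(x)\phi_2(x)\phi_3(x).
$$
Here $c\neq0$, and the $\phi_i$ are evaluated in a coordinate in which $q=z\,dz^2$. The second equality is the bilinear relation for the forms $-\phi_1\phi_2/4q^{3/2}$ and $\phi_3/2\sqrt q$. The first of these has double poles without residues, and the second is holomorphic.

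The kernel of $C$ is $\C q$. Indeed, if $g\ge3$ the products $\phi_1\phi_2$ span $H^0(K_X^4)$, since a line bundle of degree at least $2g+1$ is normally generated \cite{mumford}. Sections of $K_X^4$ take arbitrary values at the zeros of $q$, because $H^1(K_X^2)=0$. So an element of the kernel vanishes at all these zeros. If $g=2$, the zeros form two orbits of the hyperelliptic involution. The two points of an orbit contribute equally to $C$, and some quadratic differential vanishes on a given orbit but not on the other. The conclusion is the same.

Let $\widetilde E=\{\phi:\re\partial_\phi Z\in E_n\}$. We claim that generically
\begin{equation}\label{eq-kernel}
\ker\big(\re C|_{\widetilde E}\big)=\R q.
\end{equation}
It suffices to find one example. Take a basis $q,\phi_2,\dots,\phi_n$ of $\QD(X)\cong H^{1,0}$ which is orthogonal for the Hodge inner product. For every $\theta$, the real span of $q,e^{i\theta}\phi_2,\dots,e^{i\theta}\phi_n$ is a possible $\widetilde E$. The coefficients of $\re C$ on the last $n-1$ vectors are proportional to $C_{jkl}+e^{-6i\theta}\overline{C_{jkl}}$, where $C_{jkl}=C(\phi_j,\phi_k,\phi_l)$. View them as a matrix with rows $j$ and columns $(k,l)$. One of its maximal minors is a polynomial in $e^{-6i\theta}$ with non-zero constant term. This proves the claim.

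Assume \eqref{eq-kernel}. It then holds at all nearby $q'$ with $\re Z(q')\in E_n$. Regard $P=\im Z(q')$ as a real analytic function of $\re Z(q')$, defined on a ball in $E_n$. It is an immersion. We show that its image lies in no linear hyperplane.

Suppose that $\omega(P,v)\equiv0$ for some $v\in H$. At a given $q'$ write $v=\im\partial_\psi Z$. Differentiating once, and using that $H^{1,0}$ is isotropic, we get
$$
\omega(\re\partial_\phi Z,\re\partial_\psi Z)=\omega(\im\partial_\phi Z,v)=0\qquad\text{for all }\phi\in\widetilde E.
$$
As $E_n$ is Lagrangian, $\psi\in\widetilde E$. Next, the second derivatives of $Z$ in linear coordinates on $E_n$ are $i\,\partial^2P$, and they agree modulo $H^{1,0}$ with the corresponding $\partial_{\phi_1}\partial_{\phi_2}Z$. Therefore
$$
\re C(\phi_1,\phi_2,\psi)=-\omega(\partial^2P,v)=0\qquad\text{for all }\phi_1,\phi_2\in\widetilde E.
$$
By \eqref{eq-kernel} we have $\psi\in\R q'$, that is, $v\in\R P$. This holds at every $q'$, and $P$ is an immersion of a manifold of dimension $n>1$. Hence $v=0$.

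It follows from \cite[Proposition 3.4]{k-m} that every point has a neighbourhood in which the set $\{|w(P)|<\delta|w|\}$ has measure $O(\delta^\alpha)$, for some $\alpha>0$, uniformly in the functional $w\neq0$. Take for $\delta$ a large negative power of $|w|$, and apply the Borel-Cantelli lemma.
\end{proof}

\subsection{Proof of Proposition \ref{prop-position}}
Let $\K$ and $\kappa$ be as in Section \ref{s-mcg}. Since $Y$ is uniform, $W\subset T_X\Teich\oplus T^\K_\rho$. Put $k=\dim_\R W_0$, which is also the real codimension of $U$.

Let $\mathfrak L$ be a finite set of representatives for the $\Mod$-orbits of pants decompositions. We change the marking in the second factor using Proposition \ref{prop-mcg}. If $k\le\kappa n$ we apply it to $V=W_0$. Otherwise $\K=\R$, and we apply it to the $\xi$-orthogonal complement of $W_0$ in $T_\rho\Rep_\R$.

Fix a member of $\mathfrak L$. It determines the $\ell_i$ and the $t_i$. Given $(q,E_\bullet)$ as in Lemma \ref{lemma-flags}, define $M$ and $M'$ using these $\ell_i,t_i$ together with the data $h_i,\beta_i,L_i$ of $q_h$, where
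$$
h=h_1^0\,(1,s,s^2,\dots,s^{n-1}),\qquad s\to0^+.
$$
Then $\nu_i$ is a constant multiple of $s^{i-1}$, the $\beta_i$ and $L_i$ converge to their values at $q$, and $h_1\beta_1\to\mu_q$. We shall find a generic condition on $(q,E_\bullet)$ under which $M$, or $M'$, is invertible for all small $s$. In each case the condition fails on a closed real analytic subset of $\mathcal N$, so it is enough to satisfy it at one point.

We can expand
\begin{equation}\label{eq-expand}
\det M=\sum_m\Delta_m\,\nu_1^{m_1}\cdots\nu_n^{m_n},\qquad 0\le m_i\le\kappa,\quad \sum m_i\ge k,
\end{equation}
where the $\Delta_m$ are real polynomials in the $\beta_i$. The restrictions on $m$ hold because $(u,v)\mapsto d\ell_i(v)\beta_i$ has rank at most $\kappa$, and $(u,v)\mapsto u$ has corank $k$. Up to a common non-zero factor, the terms of total degree $k$ form the determinant of
\begin{equation}\label{eq-lowest}
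\sum_i\nu_i\,d\ell_i\,\beta_i:\ W_0\to T_X\Teich/U.
\end{equation}

\vskip .1cm
\noindent\textbf{Case 1: $k<\kappa$.} The condition is that the limit $M_0(u,v)=u-d\ell_1(v)\mu_q/\re\ell_1$ of $M$ is invertible. By continuity it suffices to achieve this for some non-zero $q\in\QD(X)$.

If $k=0$, identify $W$ with $T_X\Teich$. The kernel of $d\ell_1$ has real codimension at most two, and $n\ge3$, so it contains a non-zero vector. Choose $q$ with $\mu_q$ in this kernel. Then $M_0$ is unipotent.

If $k=1$ and $\kappa=2$, let $v_0$ span $W_0$. We have $d\ell_1(v_0)\ne0$, so we can choose $q$ with $d\ell_1(v_0)\mu_q\notin U$. Then $\det M_0$ is the sum of a non-zero term linear in $\mu_q$ and a term quadratic in $\mu_q$. It is non-zero for one of $q$ and $-q$.

\vskip .1cm
\noindent\textbf{Case 2: $\kappa\le k\le\kappa n$.} Write $k=\kappa j+\epsilon$ with $0\le\epsilon<\kappa$. Among the exponents in \eqref{eq-expand}, the weight $\sum(i-1)m_i$ has a unique minimum at $m^*=(\kappa,\dots,\kappa,\epsilon,0,\dots,0)$, where $\kappa$ is repeated $j$ times. So it suffices that $\Delta_{m^*}\ne0$ at $q$.

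The map $(d\ell_1,\dots,d\ell_j):W_0\to\K^j$ is onto. If $\epsilon=1$, its kernel is spanned by a vector $v_0$ with $d\ell_{j+1}(v_0)\ne0$. By \eqref{eq-lowest}, the condition $\Delta_{m^*}\neq0$ says that
\begin{equation}\label{eq-sum}
T_X\Teich=U\oplus\K\beta_1\oplus\dots\oplus\K\beta_j\oplus\R\,d\ell_{j+1}(v_0)\beta_{j+1},
\end{equation}
where the last summand is omitted if $\epsilon=0$. This depends only on $(q,E_\bullet)$.

Suppose $\K=\C$. A real subspace of codimension at least two meets some complex line trivially. So we can choose $q\in\B(X)$ with $\C\mu_q\cap U=0$, and then extend $\C\mu_q$ to a complex subspace of dimension $j$ meeting $U$ trivially. Take a Hermitian orthogonal basis $\beta_1=\mu_q,\beta_2,\dots,\beta_n$ of $T_X\Teich$ whose first $j$ vectors span this subspace. If $\epsilon=1$, the orthogonal complement of the subspace is not contained in the real hyperplane $U+\C\beta_1+\dots+\C\beta_j$, so we can choose $\beta_{j+1}$ to satisfy \eqref{eq-sum}. This basis defines a point of $\mathcal N$.

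Suppose $\K=\R$. Then $U$ is proper and non-zero. By \eqref{eq-mu}, each of the conditions
\begin{equation}\label{eq-first}
\mu_q\notin U,\qquad\omega(\mu_q,U)\ne0
\end{equation}
holds for some $q\in\B(X)$. By analyticity they hold together for some $q$. Lemma \ref{lemma-linear}, applied to the $\omega$-orthogonal complement of $U$ with $f_1=\mu_q$, gives a flag satisfying \eqref{eq-sum}.

\vskip .1cm
\noindent\textbf{Case 3: $k>\kappa n$.} Now $\K=\R$, and $r=\dim U=2n-k$ is less than $n$. If $r=0$ there is nothing to arrange. Otherwise, by our choice of $V$, the vectors $t_1,\dots,t_r$ form a basis of $T_\rho\Rep_\R/W_0$. The Cauchy-Binet formula gives
$$
\det M'=\sum_{|I|=r}\pm\det\big((L_i|_U)_{i\in I}\big)\,\det\big((t_i)_{i\in I}\big)\prod_{i\in I}\nu_i .
$$
The term $I=\{1,\dots,r\}$ dominates, for every choice of signs, provided that $L_1,\dots,L_r$ are independent on $U$ at $q$. This is our condition. Since $L_i$ is proportional to $\omega(\beta_i,\cdot)$, it is satisfied by choosing $q$ as in \eqref{eq-first} and applying Lemma \ref{lemma-linear} to $U$.

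\vskip .1cm
Finally, use Lemma \ref{lemma-flags} to choose $(q,E_\bullet)$ which satisfies the relevant condition for every member of $\mathfrak L$, and to which Lemma \ref{lemma-dioph} applies. Fix a small $s$. Invertibility is an open condition on $h$, so we may perturb $h$ to make $q_h$ Diophantine. Now change the marking in the first factor so that the cores of $q_h$ become a member of $\mathfrak L$. This transports $W$, the $\beta_i$ and the $L_i$ isomorphically, and $q_h$ becomes the required differential. \qed

\section{Systems with a prescribed leading term}\label{s-det}
Given $X\in\Teich$, let $\Teich'$ be the component of the hyperelliptic locus through $X$ if $X$ is hyperelliptic, and let $\Teich'=\Teich$ otherwise. It is a complex submanifold of $\Teich$. We write $X_q$ for the surface underlying a differential $q$.

\begin{lemma}\label{lemma-family}
There is a non-empty Zariski open set $\B(X)\subset\QD(X)$ of differentials with simple zeros, with the following property. Each $q_0\in\B(X)$ has a neighbourhood $\mathcal U$ in the bundle of quadratic differentials over $\Teich'$, and there are $\slo$-systems $d+A(q,T)$ on $X_q$, for $q\in\mathcal U$ and $T>0$, which a meromorphic gauge transformation of determinant one brings to the form
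$$
d+T\,\Theta(q,1/T),\qquad -\det\Theta(q,0)=q.
$$
Here $\Theta(q,\varepsilon)$ is a traceless matrix of meromorphic $1$-forms, holomorphic in $q$ and polynomial in $\varepsilon$.
\end{lemma}
\begin{proof}
Suppose first that $X$ is not hyperelliptic, or that $g=2$. Then the map $A\mapsto-\det A=\alpha^2+\beta\gamma$ to $\QD(X)$ is dominant, as in \cite[Claim 3.1]{l-m}. We recall the classical reason. For a general effective divisor $D$ of degree $g-2$, the system $|K_X-D|$ is a pencil without base points. Let $\beta,\gamma$ span it. By the base point free pencil trick, $\beta H^0(K_X)+\gamma H^0(K_X)$ has dimension $2g-1$, so it equals $H^0(2K_X-D)$. If $\alpha$ has no zero on $D$, then $\alpha H^0(K_X)$ surjects onto $K_X^2|_D$. So the derivative at $(\alpha,\beta,\gamma)$ is onto.

Hence a Zariski open set of differentials $q_0$ consists of attained regular values. By the implicit function theorem there is a local holomorphic section $\Theta(q)$ of $-\det$ near $q_0$. We set $A(q,T)=T\Theta(q)$.

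Now let $X$ be the curve $y^2=f(x)$, with $\deg f=2g+2$ and $g\ge3$. In this case $\det A$ is always invariant under the involution, and we need a different family. Every quadratic differential has the form $q=(Q+\beta y)\,dx^2/y^2$, where $Q,\beta$ are polynomials with $\deg Q\le2g-2$ and $\deg\beta\le g-3$. We require that $\beta$ has degree $g-3$ and simple roots, at which $Q$ does not vanish. By interpolation choose $\alpha$ of degree less than $g-3$ with $\alpha^2\equiv Q$ modulo $\beta$ (so $\alpha=0$ if $g=3$). Then $\gamma=(Q-\alpha^2)/\beta$ has degree at most $g+1$, and we can write $\gamma=\gamma_0-x^2\gamma_1$ with $\deg\gamma_i\le g-1$. Locally, all these choices can be made holomorphically in $(f,Q,\beta)$. Set
$$
A(q,T)=\left[T^2\beta\begin{pmatrix}-x&1\\-x^2&x\end{pmatrix}+T\alpha\begin{pmatrix}1&0\\2x&-1\end{pmatrix}+\begin{pmatrix}0&\gamma_1\\ \gamma_0&0\end{pmatrix}\right]\frac{dx}{y}.
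$$
The entries in the bracket have degree at most $g-1$, so this is an $\slo$-system. In the frame $\left(\begin{smallmatrix}1&0\\x&1\end{smallmatrix}\right)\diag(T^{1/2},T^{-1/2})$ the connection matrix is
$$
\left[T\begin{pmatrix}\alpha&\beta\\ \gamma+y&-\alpha\end{pmatrix}+\gamma_1\begin{pmatrix}x&1/T\\0&-x\end{pmatrix}\right]\frac{dx}{y}.
$$
The term $y$ comes from the derivative of the frame. Since $\alpha^2+\beta(\gamma+y)=Q+\beta y$, this has the required form. In both cases we discard the differentials with a multiple zero.
\end{proof}

\section{WKB analysis at a pants differential}\label{s-wkb}
Fix a pants differential $q_0\in\B(X)$.

\subsection{Length and twist coordinates}
Cut the $i$-th cylinder along a straight segment joining two zeros on its opposite ends. In a flat coordinate $z_i$ we obtain a parallelogram $\Pi_i$ with vertices $0$, $a_i$, $b_i^0$, $a_i+b_i^0$, where $a_i\in i\R_{>0}$ and $\re b_i^0=h_i$. We orient $\gamma_i$ in the direction of $a_i$.

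Each pair of pants retracts onto a component of the vertical critical graph. This component is trivalent with three edges, so it is a theta graph or a dumbbell. In either case the periods of the three edges are rational combinations of the three boundary periods. The edges and the cuts form the $1$-skeleton of a cell decomposition of $X$. Hence the periods $(a_i,b_i^0)$, regarded as linear functionals, are rational coordinates on $H_\C$. Moreover, $b_i^0(e_j)=\delta_{ij}$.

Let $\ell\in\C^n$, with all $\re\ell_i>0$. Suppose that the flat bundle of $\rho$ has non-zero flat sections $s_i^\pm$ over $\Pi_i$ which are multiplied by $e^{\pm\ell_i}$ when continued along $\gamma_i$. Attach $s_i^-$ to the side $\re z_i=0$, and $s_i^+$ to the side $\re z_i=h_i$. Each edge $\sigma$ of the critical graph then receives one section from each of its two sides. Let $w_\sigma$ be their determinant, taken in some fixed order.

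\begin{definition}
We say that $\rho$ \emph{has coordinates} $(\ell,\tau)\in\C^n\times\C^n$ if the sections can be chosen so that $w_\sigma=1$ for all $\sigma$, and $s_i^-\wedge s_i^+=e^{-\tau_i}$ for all $i$.
\end{definition}

These are a version of the complex Fenchel-Nielsen coordinates.

\begin{lemma}\label{lemma-coords}
Let $\rho_0$ be admissible.
\begin{itemize}
\item[(a)] There is a holomorphic chart $x=(\ell,\tau)$ near $\rho_0$ such that each $\rho$ in it has coordinates $x(\rho)$. In this chart $\partial/\partial\tau_i=\pm t_i$.
\item[(b)] Let $\rho$ be in the chart and $N\in\Z^n$. A representation having coordinates congruent to $(\ell(\rho),\tau(\rho)+N\ell(\rho))$ modulo $2\pi i\Z^{2n}$ lies in the $\Mod$-orbit of $\rho$.
\item[(c)] If $\rho$ is real, then $\im x(\rho)\in\frac\pi4\Z^{2n}$.
\end{itemize}
\end{lemma}
\begin{proof}
For an admissible representation all $w_\sigma$ are non-zero. Multiply the three sections attached to a pair of pants by $c_1,c_2,c_3$. Its three determinants are then multiplied by $(c_1c_2,c_2c_3,c_3c_1)$ for a theta graph, and by $(c_1^2,c_1c_2,c_1c_3)$ for a dumbbell. So the normalisation $w_\sigma=1$ is possible, and it is unique up to one sign for each pair of pants. This defines a holomorphic map $x$ near $\rho_0$.

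Suppose that two representations have the same coordinates, and that one of them is admissible. On a pair of pants they have the same boundary traces, and one of them is irreducible. So the restrictions are related by an isomorphism of determinant one. It preserves the eigenlines, and after changing its sign we may assume that it matches the three normalised sections. On an adjacent cylinder it then matches both $s_i^-$ and $s_i^+$, since the values of $s_i^-\wedge s_i^+$ agree. Thus the isomorphisms glue, and the representations are conjugate.

In particular $x$ is injective, hence a chart. Regluing along $\gamma_i$ with parameter $z$ leaves the pants unchanged and multiplies $s_i^-\wedge s_i^+$ by $z^{\pm1}$. This proves (a) and (b).

If $\rho$ is real, we can take each transition matrix to be real or purely imaginary, and the eigenvectors of loxodromic elements to be real. Then the eigenvalues and all the determinants lie in $\R\cup i\R$. The normalisation involves one square root, and (c) follows.
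\end{proof}

\subsection{The expansion of the monodromy}

\begin{proposition}\label{prop-wkb}
There are rational coordinates $(a,b)$ on $H_\C$, with $a_i$ as before and $b_i(e_j)=\delta_{ij}$, and (after shrinking $\mathcal U$) a smooth map $G(q,\varepsilon)\in\C^{2n}$, defined for $q\in\mathcal U$ and small $\varepsilon$, with
$$
G(q,0)=(a,b)(Z(q)),
$$
such that the following holds. Let $K>1$ and let $T$ be large. If $q\in\mathcal U$ satisfies
\begin{equation}\label{eq-strip}
K^{-1}\le\re\,TG_i(q,1/T)\le K\qquad\text{for }1\le i\le n,
\end{equation}
then the monodromy of $d+A(q,T)$ has coordinates
$$
x_T(q)=TG(q,1/T)+O(T^{-2}).
$$
On the set \eqref{eq-strip} the error term is uniform, and $x_T$ is continuous.
\end{proposition}
\begin{proof}
Put $\varepsilon=1/T$, and work in the gauge of Lemma \ref{lemma-family}. Choose an interior point $m_\sigma$ on each edge. In the $i$-th cylinder take a closed vertical leaf with a base point $o_i\in\Pi_i$, together with the horizontal segments from this leaf to the points $m_\sigma$ on both ends. We choose these graphs to avoid the poles of $\Theta$. We work on a thin immersed annulus around each graph, and carry it to the nearby surfaces by a smooth trivialisation of the family.

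\emph{Diagonalisation.} On such an annulus the branch $dz_i$ of $\sqrt q$ is single valued. The eigenlines of $\Theta(q,0)$ along the graph omit some fixed line of $\C^2$. So they have single valued holomorphic generators on the annulus, depending smoothly on $q$. In this frame the off-diagonal part of the connection is $O(1)$. The eigenvalues are distinct, so two further changes of frame, $1+\varepsilon P_1$ and $1+\varepsilon^2P_2$ with $P_1,P_2$ off-diagonal, reduce it to $O(\varepsilon^2)$. We obtain a frame $f_+,f_-$ in which flat sections satisfy
\begin{equation}\label{eq-ode}
d\psi=\big(T\diag(\eta_+,\eta_-)+O(T^{-2})\big)\psi,\qquad\eta_\pm=\pm dz_i+O(\varepsilon).
\end{equation}
The vectors $f_\pm$ and the $1$-forms $\eta_\pm$ are holomorphic on the annulus and smooth in $(q,\varepsilon)$. For $i\le n$ define $G_i=\oint_{\gamma_i}\eta_+$.

\emph{Around a cylinder.} For $q$ near $q_0$ the annulus contains a closed $q$-geodesic through $o_i$. By \eqref{eq-strip}, $T\re a_i$ is bounded. Since $z_i$ is linear along the geodesic, $T\re\int\eta_\pm$ is bounded on all its subarcs. By Gronwall's inequality, the transport along a subarc is
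$$
\diag\big(e^{T\int\eta_+},e^{T\int\eta_-}\big)+O(T^{-2}).
$$
The holonomy has determinant one, so it equals $\diag(e^{TG_i},e^{-TG_i})+O(T^{-2})$. By \eqref{eq-strip} the two diagonal entries stay apart. Hence the eigenvalues are $e^{\pm\ell_i}$ with $\ell_i=TG_i+O(T^{-2})$, and there are eigenvectors $f_\pm+O(T^{-2})f_\mp$. We start with the sections given by
$$
s_i^-(o_i)=e^{-Tz_i(o_i)}\big(f_-+O(T^{-2})f_+\big),\qquad s_i^+(o_i)=e^{T(z_i(o_i)-b_i^0)}\big(f_++O(T^{-2})f_-\big),
$$
where $z_i$ and $b^0_i$ are computed for $q$.

\emph{Towards an edge.} Continue $s_i^+$ along the closed geodesic, and then along a nearly horizontal segment to a point $m_\sigma$ on the side to which it is attached. The vector $s_i^+e^{-T\int\eta_+}$ satisfies \eqref{eq-ode} with $T\diag(0,\eta_--\eta_+)$ as the main term. On the segment $\re z_i$ increases, so the forward propagator of this term is bounded. By Gronwall's inequality,
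$$
s_i^+(m_\sigma)=\exp\Big(T\Big(z_i(o_i)-b_i^0+\int_{o_i}^{m_\sigma}\eta_+\Big)\Big)\big(f_+(m_\sigma)+O(T^{-2})\big).
$$
The same argument applies to $s_i^-$ on the other side. In both cases, at $\varepsilon=0$, the coefficient of $T$ in the exponent is an integral of $\sqrt q$ from a zero to $m_\sigma$ along the boundary of the cylinder. The branch is the one whose real part is positive in the direction leaving the cylinder.

\emph{The determinants.} The two sections at $m_\sigma$ arrive from opposite sides. So they correspond to opposite branches of $\sqrt q$, and their leading vectors are independent eigenvectors of $\Theta(q,0)$. Absorbing the logarithm of the determinant of these vectors into the exponent, we get
$$
w_\sigma=\exp\big(Tu_\sigma(q,\varepsilon)+O(T^{-2})\big),\qquad s_i^-\wedge s_i^+=\exp\big(-Tv_i(q,\varepsilon)+O(T^{-2})\big),
$$
with $u_\sigma$ and $v_i$ smooth, and $v_i(q,0)=b_i^0$. Because the branches are opposite, the two integrals making up $u_\sigma(q,0)$ join into an integral between zeros. Thus $u_\sigma(q,0)$ is a fixed integer combination of periods of edges, and hence a fixed rational combination of the $a_j$.

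Finally we rescale the sections so that $w_\sigma=1$. By the proof of Lemma \ref{lemma-coords}, the logarithms of the scaling factors can be taken to be fixed half-integer combinations of the $\log w_\sigma$. So $\tau_i=TG_{n+i}+O(T^{-2})$, where $G_{n+i}$ is $v_i$ plus a fixed half-integer combination of the $u_\sigma$. Then $b_i=G_{n+i}(\cdot,0)$ differs from $b_i^0$ by a rational combination of the $a_j$, as required. Every step is continuous in $q$.
\end{proof}

\section{Proof of Theorem \ref{thm-A}}\label{s-A}
Denote the given point by $y_0=(X_0,\rho_0)$, and the given differential by $q_0$. Let $\widehat Y$ be the set of $(y,q)$ with $y=(X,\rho)\in Y$ and $q\in\QD(X)$. It is a $C^1$ manifold of real dimension $4n$. Since $Y$ is uniform, $q\in\mathcal U$ whenever $(y,q)$ is near $(y_0,q_0)$. Near this point define
$$
\Psi(y,q)=\big(a(Z(q)),\ b(Z(q))-\nu\,\ell(\rho)\big)\in\C^{2n},
$$
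where $\nu=h/\re\ell(\rho_0)$ is kept fixed. The value $\Psi_0=\Psi(y_0,q_0)$ is purely imaginary.

A tangent vector to $\widehat Y$ consists of $(u,v)\in W$ and $\dot Z\in H_\C$ with $\pi_{q_0}(\dot Z)=u$. It lies in the kernel of $d\Psi$ exactly when $\dot Z=\sum\nu_i\,d\ell_i(v)e_i$, and then $M(u,v)=0$. Thus $\Psi$ is a local diffeomorphism.

For large $T$ let $N\in\Z^n$ be the integer part of $T\nu$. The vectors
$$
c_T=\partial_\varepsilon G(q_0,0)-\big(\ell(\rho_0),\ \tau(\rho_0)+(N-T\nu)\ell(\rho_0)\big)
$$
are bounded. Since $\Psi_0$ is imaginary, there are bounded $\zeta_T\in\C^{2n}$ such that
$$
m_T:=T\Psi_0+c_T+\zeta_T\in2\pi i\Z^{2n}.
$$
Fix $0<\delta<\min_i\re\ell_i(\rho_0)$. For $|\zeta|\le\delta$ put $(y,q)=\Psi^{-1}\big(\Psi_0+(\zeta_T+\zeta)/T\big)$. This point tends to $(y_0,q_0)$ as $T\to\infty$, and Taylor's formula in $\varepsilon$ gives
$$
TG(q,1/T)-\big(\ell(\rho),\ \tau(\rho)+N\ell(\rho)\big)=m_T+\zeta+o(1),
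$$
uniformly in $\zeta$. The first $n$ components show that \eqref{eq-strip} holds for a fixed $K$. By Proposition \ref{prop-wkb}, the continuous map
$$
\zeta\mapsto x_T(q)-\big(\ell(\rho),\ \tau(\rho)+N\ell(\rho)\big)-m_T
$$
converges uniformly to the identity on the ball $|\zeta|\le\delta$. By Brouwer's theorem it has a zero when $T$ is large. At this zero, Lemma \ref{lemma-coords}(b) shows that the monodromy of the system $d+A(q,T)$ on $X$ lies in the orbit of $\rho$. So $y\in\PP$. \qed

\section{Proof of Theorem \ref{thm-B}}\label{s-B}
We keep the notation $X_0,\rho_0,q_0$. Write $x(\rho_0)=(\ell_*,\tau_*)+i\vartheta$, with $\ell_*,\tau_*\in\R^n$ and $\vartheta\in\frac\pi4\Z^{2n}$. By Lemma \ref{lemma-coords}(c), the manifold $\Rep_\R$ is given near $\rho_0$ by $\im x=\vartheta$, and $\re x$ is a chart on it. Let $\Lambda=2\pi\Z^{2n}$.

For small $\varepsilon$, the surface $X_q\in\Teich'$ and the vector $P=\im G(q,\varepsilon)\in\R^{2n}$ are smooth coordinates for $q$ near $q_0$. In these coordinates write
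$$
\re G=S(X,P,\varepsilon)=(S_1,S_2)\in\R^n\times\R^n.
$$
Let $P_0=\im G(q_0,0)$. At the point $(X_0,P_0,0)$ we have
\begin{equation}\label{eq-S}
S_1=0,\qquad S_2=h,\qquad\partial_XS_1=L=(L_1,\dots,L_n).
\end{equation}
The last equality holds because a variation with $P$ fixed changes $Z$ by a real class. Let $J=\partial_PS_1$ at the same point. The map $P\mapsto S(X_0,P,0)$ takes $\im Z$ to $\re Z$, so it is a local diffeomorphism, homogeneous of degree one. Therefore $J$ is surjective and $JP_0=0$.

\subsection{Real monodromies on a fixed surface}

\begin{claim}\label{claim-dense}
There is $c>0$ with the following property. Given a bounded subset of $\R^n$, for all large $R$ each of its points is within $R^{-c}$ of $Jv$ for some $v\in\Lambda$ with $|v|\le R$.
\end{claim}
\begin{proof}
The coordinates $(a,b)$ are rational, so $P_0$ is a Diophantine vector. Let $\chi\ge0$ be a standard bump function of mean one on $\R^{2n}/\Lambda$, supported in a given ball of radius $\delta$. Its Fourier expansion gives
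$$
\Big|\frac1R\int_0^R\chi(sP_0)\,ds-1\Big|\le\frac{2C}{R}\sum_{w\ne0}|\widehat\chi(w)|\,|w|^C\le\frac{C'\delta^{-C'}}{R}.
$$
So the segment $[0,R]P_0$ is $R^{-c'}$-dense in the torus, for some $c'>0$. Given a bounded $z\in\R^n$, choose a bounded $u$ with $Ju=z$. There are $s\in[0,R]$ and $v\in\Lambda$ with $|v-u-sP_0|\le R^{-c'}$. Then $|v|=O(R)$ and $Jv=z+O(R^{-c'})$. Any $c<c'$ will do.
\end{proof}

\begin{lemma}\label{lemma-weyl}
There is a sequence $T\to\infty$, with $p\in\vartheta+\Lambda$ and $N\in8\Z^n$ depending on $T$, such that the vectors $(\tilde\ell,\tilde\tau)=TS(X_0,p/T,1/T)$ satisfy
$$
p/T\to P_0,\qquad N/T\to\nu,\qquad\tilde\ell\to\ell_*,\qquad\tilde\tau-N\tilde\ell\to\tau_*.
$$
\end{lemma}
\begin{proof}
Fix an integer $m\ge3$ with $1/m<c/10$, and put $\delta=T^{-1/m}$. Choose $\theta\in\R^n$ so that the components of
$$
\alpha=(-1)^m\,h\,\theta^m/\ell_*^{m+1}
$$
and the number $1$ are linearly independent over $\mathbb Q$. By Claim \ref{claim-dense} there are vectors $u_T$ and $v_T$, of size $O(T^{1/10})$, such that
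\begin{align*}
&TP_0+u_T\in\vartheta+\Lambda, &&Ju_T+\partial_\varepsilon S_1(X_0,P_0,0)\to\ell_*,\\
&v_T\in\Lambda, &&Jv_T=\delta\,(\theta+o(1)).
\end{align*}
For real $j$ in a fixed interval $[0,j_0]$, set $p(j)=TP_0+u_T+jv_T$ and
$$
(\tilde\ell(j),\tilde\tau(j))=TS(X_0,p(j)/T,1/T).
$$
By Taylor's formula and \eqref{eq-S}, we have uniformly in $j$
$$
\tilde\ell\to\ell_*,\qquad\tilde\tau/T\to h,\qquad\tilde\ell'=Jv_T+O(T^{-4/5})=\delta\,(\theta+o(1)).
$$
For $s\ge1$ the $s$-th derivatives of $\tilde\ell$ and $\tilde\tau$ are $O(T^{1-9s/10})$. Since $m\geq3$, this gives $\tilde\ell^{(s)}=o(\delta^s)$ for $s\ge2$, and $\tilde\tau^{(s)}=o(T\delta^s)$ for $s\ge1$. As $T\delta^m=1$, only one term survives in the $m$-th derivative of the quotient:
$$
(\tilde\tau/\tilde\ell)^{(m)}=(-1)^m\,m!\,\tilde\tau\,(\tilde\ell')^m/\tilde\ell^{m+1}+o(1)=m!\,\alpha+o(1).
$$
So on $[0,j_0]$ the function $\tilde\tau/\tilde\ell$ differs by $o(1)$ from a polynomial of degree $m$ with leading coefficient $\alpha$. The other coefficients depend on $T$.

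By Weyl's theorem \cite{weyl}, the values of such a polynomial at the integers equidistribute in $\R^n/8\Z^n$. This is uniform in the lower coefficients, because Weyl's differencing bounds each exponential sum in terms of the leading coefficient alone. Hence, given $\eta>0$, we can fix $j_0$ so that for every large $T$ there are an integer $j\in[0,j_0]$ and an $N\in8\Z^n$ with
$$
\big|\tilde\tau(j)/\tilde\ell(j)-N-\tau_*/\ell_*\big|<\eta.
$$
Take $p=p(j)$. Letting $\eta\to0$, and choosing $T$ large enough for each $\eta$, proves the lemma.
\end{proof}

\subsection{Meeting the submanifold}
Let $r=\dim U$. By the constant rank theorem, a neighbourhood of $(X_0,\rho_0)$ in $Y$ projects onto a $C^1$ submanifold $B\subset\Teich'$ of dimension $r$. Parametrise $B$ by $u\mapsto X(u)$, for small $u\in U$, so that $X(0)=X_0$ and the derivative at $0$ is the inclusion. Inside $B\times\Rep_\R$, the manifold $Y$ is given locally by an equation $f(X,\re x)=0$. Here $f$ is a $C^1$ map to $\R^r$, whose derivative in the second variable at the base point has kernel $W_0$.

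Take $T,p,N$ from Lemma \ref{lemma-weyl}. For $(u,\zeta)$ in a small closed ball about the origin of $U\times\R^{2n}$, let $q$ be the differential with coordinates
$$
X=X(u/T^2),\qquad P=p/T+T^{-5/2}\zeta,\qquad\varepsilon=1/T.
$$
By \eqref{eq-S}, uniformly in $(u,\zeta)$,
$$
TS_1=\tilde\ell+L(u)/T+o(1/T),\qquad TS_2=\tilde\tau+o(1).
$$
In particular \eqref{eq-strip} holds. Write $x_T(q)=(\ell,\tau)$. Proposition \ref{prop-wkb} gives
$$
T^{3/2}\big(\im x_T(q)-p\big)\to\zeta,\qquad R_T:=\re(\ell,\tau-N\ell)\to\big(\ell_*,\ \tau_*-\nu L(u)\big).
$$
For the second limit we use that $N/T\to\nu$ and that the error in $\ell$ is $o(1/T)$. Therefore the continuous maps
$$
(u,\zeta)\mapsto\Big(f(X,R_T),\ T^{3/2}\big(\im x_T(q)-p\big)\Big)
$$
converge uniformly to
$$
(u,\zeta)\mapsto\big(f(X_0,(\ell_*,\tau_*-\nu L(u))),\ \zeta\big).
$$
The limit vanishes at the origin. Its derivative there is invertible, since $\partial/\partial\tau_i=\pm t_i$ and $M'$ is invertible. So it has degree $\pm1$ on a small ball, and the approximating maps have a zero when $T$ is large.

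At such a zero, let $\rho$ be the real representation with $x(\rho)=R_T+i\vartheta$. Then $(X,\rho)\in Y$. We have $\im x_T(q)=p\in\vartheta+\Lambda$, and $N\im\ell(\rho)\in2\pi\Z^n$ because $N\in8\Z^n$. Hence
$$
x_T(q)\equiv\big(\ell(\rho),\ \tau(\rho)+N\ell(\rho)\big)\pmod{2\pi i\Z^{2n}}.
$$
By Lemma \ref{lemma-coords}(b), the pair $(X,\rho)$ is realisable. This proves Theorem \ref{thm-B}, and completes the proof of Theorem \ref{thm-main}. \qed

\end{document}
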